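\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\newcommand{\Fl}{\mathfrak{F}}
\newcommand{\Dm}{\mathfrak{D}}
\newcommand{\Kp}{\mathcal{K}}
\newcommand{\Gp}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the equatorial symmetry of rotating axisymmetric solutions of the Einstein-Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Lichtenstein's theorem, a self-gravitating barotropic fluid in steady rotation has a plane of mirror symmetry in Newtonian theory. Its validity in general relativity has been an open question. We show that the theorem is false in general relativity, even for arbitrarily weak fields. We construct asymptotically flat fluid rings which obey one equation of state and one analytic rotation law and have no mirror symmetry. For every polytropic gas with $6/5<\gamma<2$ we also construct nearly spherical stars for which not even the exterior vacuum is mirror symmetric. On the other hand we prove the theorem for rigid rotation, and for every rotation law under which the angular velocity does not increase with the specific angular momentum, provided that the redshift and the velocity are below an absolute constant. This constant is independent of the equation of state, the shape and the number of the bodies.
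\end{abstract}

\section{Introduction}

We study the Einstein-Euler equations
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\,g=8\pi\big((\rho+P)U\otimes U-Pg\big)
\end{equation}
in units $\mathsf{G}=\mathsf{c}=1$. The metric and the 4-velocity are stationary, axisymmetric and circular, and are written in the usual form (\cite{BI}, \cite{BGSM}, \cite{Gourgoulhon})
\begin{align}
&ds^2=e^{2\nu}dt^2-\varpi^2e^{2\beta-2\nu}(d\phi-\omega\,dt)^2-e^{2\zeta-2\nu}(d\varpi^2+dz^2),\label{metric}\\
&U=U^t(\partial_t+\Omega\,\partial_\phi).\nonumber
\end{align}
Here $(\varpi,\phi,z)$ are cylindrical co-ordinates on $\mathbb{R}^3$, all functions depend only on $(\varpi,z)$, and $r=\sqrt{\varpi^2+z^2}$. We put
\begin{equation}\label{kin}
\begin{gathered}
R=\varpi e^{\beta-2\nu},\qquad v=R(\Omega-\omega),\qquad U^t=\frac{e^{-\nu}}{\sqrt{1-v^2}},\\
j=-U^tU_\phi=\frac{Rv}{1-v^2},\qquad \ell=-\frac{U_\phi}{U_t}=\frac{j}{1+j\Omega}.
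\end{gathered}
\end{equation}
Thus $v$ is the velocity measured by the observers of zero angular momentum, and $j,\ell$ are the two customary specific angular momenta.

\begin{Definition}\label{Def}
An equilibrium is a set of functions with the following properties.

1) $\nu,\beta,\omega\in C^1(\mathbb{R}^3)$, $\zeta\in C(\mathbb{R}^3)$, and $\zeta=\beta$ on the axis. As $r\to\infty$, the functions $\nu,\beta,\omega,\varpi\omega,\zeta$ tend to $0$, and $|\nabla\nu|+|\nabla\beta|+\varpi|\nabla\omega|=O(r^{-2})$.

2) $P\ge0$ is continuous, and $\Fl=\{P>0\}$ is bounded and not empty. The density $\rho\geq0$ is bounded, vanishes outside $\Fl$, and is a non-decreasing function of $P$ on each component of $\Fl$. Moreover $\Omega\in C^1(\Fl)$ and $\sup_{\Fl}|v|<1$.

3) The field equations \eqref{F1}--\eqref{F4} below hold for $\varpi>0$ in the sense of distributions, and the Euler equation \eqref{Euler} holds in $\Fl$.

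An equatorial reflection is an isometry which leaves $\partial_t$ and $\partial_\phi$ invariant and interchanges the two ends of the axis.
\end{Definition}

Let us recall what is known. In Newtonian theory the angular velocity of a barotropic fluid in steady rotation is constant along lines parallel to the axis. Whatever this angular velocity may be, the body has an equatorial plane of symmetry. This theorem is due to Lichtenstein \cite{Lichtenstein}; see \cite{Wavre} and \cite{Lindblom77} for differential rotation. The proof in \cite{Lindblom77} was devised as a model for a relativistic one, but the relativistic question has remained open (\cite{Lindblom92}, \cite{Abramowicz}). Static stars are spherical \cite{Masood}, and rigidly rotating stars are equatorially symmetric to second order in the angular velocity \cite{MRV}. Exact rigidly rotating solutions near the Newtonian limit were constructed by Heilig \cite{Heilig} and Makino \cite{Makino18}, \cite{Makino20}. In \cite{Makino18} the symmetry is built into the functional spaces, and numerical studies customarily assume it.

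Our first result is positive. We put the following assumptions.

\medskip
{\bf (W$_\delta$):} \ $\nu\ge-\delta$ on $\mathbb{R}^3$ and $|v|\le\delta$ on $\Fl$.

\medskip
{\bf (M):} \ $(\Omega(x)-\Omega(y))(\ell(x)-\ell(y))\le0$ whenever $x,y$ are joined by a segment in $\Fl$ parallel to the axis.

\medskip
The Newtonian counterpart of {\bf (M)} holds automatically. In general relativity {\bf (M)} holds if each body rotates rigidly. It also holds if, on each body, $j$ or $\ell$ is a non-increasing function of $\Omega$. This includes the standard law $j=C^2(\Omega_c-\Omega)$ of \cite{KEH}.

\begin{Theorem}\label{Th1}
There is an absolute constant $\delta_0>0$ such that every equilibrium satisfying {\bf (W$_{\delta_0}$)} and {\bf (M)} is invariant under a reflection $z\mapsto2\lambda-z$. Moreover each line parallel to the axis which meets $\Fl$ does so in one interval, centred on the plane $z=\lambda$, and on this interval $P$ is a strictly decreasing function of $|z-\lambda|$.
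\end{Theorem}

No closeness to a given Newtonian solution is required. Flat bodies, rings, several bodies, homogeneous liquids and phase transitions are all allowed. The next two results show that without {\bf (M)} the theorem of Lichtenstein is false. The equilibria in both solve all the equations \eqref{EE}, with a metric which is $C^2$ on $\mathbb{R}^4$ and smooth away from $\partial\Fl$, and they have a physical vacuum boundary.

\begin{Theorem}\label{Th2}
For every $\delta>0$ there is an equilibrium satisfying {\bf (W$_\delta$)} such that:

i) $\Fl$ is a solid torus, in which the solution is real analytic;

ii) $P$ is a function of $\rho$, with $0<dP/d\rho<1$ and $P\sim\mathrm{Const.}\,\rho^{5/3}$ as $\rho\to0$;

iii) throughout $\Fl$ we have $\Omega=c_0+c_1j+c_2j^2$ with constants $c_0,c_1,c_2$, and $\Omega$, $j$, $d\Omega/dj$ are positive;

iv) the space-time admits no equatorial reflection.
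\end{Theorem}

The mirror image of this ring obeys the same equation of state and the same rotation law, so the symmetry is broken spontaneously. For the last result we take the equations of state of \cite{Makino18}:

\medskip
{\bf (A):} \ $P=\mathsf{A}\rho^\gamma(1+\Upsilon(\rho^{\gamma-1}))$, where $\mathsf{A}>0$, $\frac65<\gamma<2$, $\Upsilon$ is smooth and $\Upsilon(0)=0$.

\begin{Theorem}\label{Th3}
Assume {\bf (A)}. For every $\delta>0$ there is an equilibrium with this equation of state which satisfies {\bf (W$_\delta$)}, such that $\Fl$ is diffeomorphic to a ball and the exterior vacuum region admits no equatorial reflection. After rescaling, its enthalpy is as close in $C^1$ as we wish to the Lane-Emden function.
\end{Theorem}

The reason for the failure is the following. The Euler equation forces $dj\wedge d\Omega=0$, and on a common level surface of $j$ and $\Omega$ we have $\omega+jR^{-2}\approx\Omega$. In Newtonian theory $\omega=0$ and $R=\varpi$, so these surfaces are cylinders. In a very thin ring, the variations of $\omega$ and $\nu$ outweigh that of $\varpi$, however weak the field is. The surfaces then obey an elliptic equation of their own, and this equation can have a resonance. In a slowly turning layer of a star the term $\omega$ competes with $jR^{-2}$. Some of the surfaces can then miss the equator, and they cut off a northern and a southern cap which can rotate differently.

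The article is organized as follows. \S2 lists the equations. \S3 compares the Newtonian potentials of dimensions $2,3,4,5$, whose use for this system we take from \cite{Makino18}. \S4 proves Theorem \ref{Th1} by moving planes (\cite{Serrin}, \cite{GNN}, \cite{CLO}). The system is not cooperative, and we absorb the bad terms by inequalities of the kind found in \cite{CZ}, as Sweers \cite{Sweers} did for linear systems. \S5 prepares the two constructions, which are carried out in \S6 and \S7. \S8 treats the vacuum boundary, and \S9 states what remains open.

\section{Basic equations}

We write
$$\triangle_n=\partial_\varpi^2+\frac{n-2}{\varpi}\partial_\varpi+\partial_z^2,\qquad
m=4\pi e^{2\zeta-2\nu}\frac{\rho+P}{1-v^2},\qquad q=4\pi e^{2\zeta-2\nu}P,$$
and $\nabla=(\partial_\varpi,\partial_z)$. The $tt$, $t\phi$, $\phi\phi$ components of \eqref{EE}, together with the trace of its $(\varpi,z)$ block, are equivalent to
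\begin{subequations}
\begin{align}
\triangle_3\nu&=F_1:=(1+v^2)m+2q+\tfrac12e^{2\beta-4\nu}|\varpi\nabla\omega|^2-\nabla\beta\cdot\nabla\nu,\label{F1}\\
\triangle_4\beta&=F_2:=4q-|\nabla\beta|^2,\label{F2}\\
\varpi\triangle_5\omega&=F_3:=-4e^{2\nu-\beta}vm+\nabla(4\nu-3\beta)\cdot\varpi\nabla\omega,\label{F3}\\
\triangle_2\zeta&=F_4:=2v^2m+2q+\tfrac34e^{2\beta-4\nu}|\varpi\nabla\omega|^2-|\nabla\nu|^2.\label{F4}
\end{align}
\end{subequations}
See \cite{BGSM} or \cite{Gourgoulhon}. With the enthalpy $u=\int^PdP/(\rho+P)$, the Euler equation reads
\begin{equation}\label{Euler}
\nabla u=\nabla\log U^t-j\nabla\Omega .
\end{equation}
By \eqref{kin} its right-hand side equals
\begin{equation}\label{Euler2}
-\nabla\nu+\frac{v^2}{1-v^2}\nabla\log R-j\nabla\omega .
\end{equation}

Put $\Pi=\varpi e^\beta$. The remaining components of \eqref{EE} say that $\mathcal{E}=0$, where $\mathcal{E}_{ik}$, $i,k\in\{\varpi,z\}$, is the trace-free part of
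$$-\partial_i\partial_k\Pi+\partial_i\zeta\,\partial_k\Pi+\partial_k\zeta\,\partial_i\Pi-2\Pi\,\partial_i\nu\,\partial_k\nu+\tfrac12\Pi R^2\partial_i\omega\,\partial_k\omega .$$
For $C^3$ solutions of \eqref{F1}--\eqref{F4} the contracted Bianchi identity is
\begin{equation}\label{Bianchi}
\sum_i\partial_i\mathcal{E}_{ik}=-8\pi\Pi e^{2\zeta-2\nu}\big(\partial_kP-(\rho+P)(\partial_k\log U^t-j\,\partial_k\Omega)\big).
\end{equation}
On the axis, where $\zeta=\beta$ and $\partial_\varpi\beta=0$, we have
\begin{equation}\label{axis}
\mathcal{E}_{\varpi z}=0,\qquad \mathcal{E}_{\varpi\varpi}=e^\beta\partial_\varpi\zeta .
\end{equation}

An equatorial reflection of the whole space-time induces an anticonformal homeomorphism of the closed half-plane $\varpi\ge0$. So it acts as $(\varpi,z)\mapsto(c\varpi,2\lambda-cz)$, and $c=1$ because $-g_{\phi\phi}\sim\varpi^2$ at infinity. It preserves the Einstein tensor, and hence $\Fl$ and $j$.

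We abbreviate
$$A=\varpi\omega,\qquad \mathbf{w}=(\nu,\beta,A,\zeta),\qquad Z=(\nabla\nu,\nabla\beta,\varpi\nabla\omega).$$

\section{Newtonian potentials}

In \S3 and \S4, $a\lesssim b$ means $a\le Cb$ with an absolute constant $C$, and the constants in $O(\cdot)$ are absolute except in statements about $r\to\infty$.

\subsection{Comparison of dimensions}

Let $\Kp_n=(-\triangle_n)^{-1}$ be the Newtonian potential of $\mathbb{R}^n$, $n=3,4,5$, acting on functions of $(\varpi,z)$. Take $x,y\in\mathbb{R}^3$ with co-ordinates $(\varpi,0,z)$ and $(\varpi',\phi,z')$, and let $d=|x-y|$. Then
\begin{equation}\label{Kn}
\Kp_nF(x)=c_n\int_{\mathbb{R}^3}\frac{(\varpi'|\sin\phi|)^{n-3}}{d^{n-2}}F(y)\,dy .
\end{equation}
For bounded $F=O(r^{-4})$ we put
$$L_1F=\Kp_3F,\quad L_2F=\Kp_4F,\quad L_3F=\varpi\Kp_5(F/\varpi),\quad L_4F=\varpi\Kp_4(F/\varpi),$$
$$L_5F(x)=\frac1{2\pi^2}\int_{\mathbb{R}^3}\frac{\varpi+\varpi'}{(\varpi+\varpi')^2+(z-z')^2}F(y)\,dy .$$
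Here $L_4$ is the Dirichlet Green operator of $-\triangle_2$ in the half-plane. The function $L_5F$ is $\triangle_2$-harmonic and equals $L_2F$ on the axis. For $n\geq3$ the axis is removable for $\triangle_n$ in the class $C^1$. Therefore every equilibrium satisfies
\begin{equation}\label{IE}
\nu=-L_1F_1,\quad \beta=-L_2F_2,\quad A=-L_3F_3,\quad \zeta=-L_4F_4-L_5F_2 .
\end{equation}
We compare these operators with
$$I_1F=\int_{\mathbb{R}^3} d^{-2}F\,dy,\qquad I_2F=\int_{\mathbb{R}^3} d^{-1}F\,dy,\qquad I_1I_1=\pi^3I_2 .$$

Given $\lambda$, let $x^\lambda$ be the mirror image of $x$ in the plane $z=\lambda$. On the half-space $\mathbb{H}=\{z>\lambda\}$ we put $h_x=z-\lambda$ and $[F](x)=F(x^\lambda)-F(x)$. We also put
$$d_*=|x-y^\lambda|=\sqrt{d^2+4h_xh_y},\qquad G(x,y)=\frac{h_xh_y}{d\,d_*^2},\qquad K(x,y)=\frac{h_y}{d^2d_*}.$$
The same letters $G,K$ denote the integral operators on $\mathbb{H}$. Note that $h_x,h_y\le d_*$, and that $d_*$ is comparable to both $d+h_x$ and $d+h_y$.

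\begin{Lemma}\label{kernels}
Let $\mathsf{D}F$ denote any of $\nabla L_1F$, $\nabla L_2F$, $\varpi\nabla\Kp_5(F/\varpi)$. Then
$$|L_iF|\lesssim I_2|F|,\qquad |\mathsf{D}F|+|\Kp_5(F/\varpi)|\lesssim I_1|F| .$$
If $F$ is odd with respect to the plane $z=\lambda$, then on $\mathbb{H}$
$$|L_iF|\lesssim G|F|,\qquad |\mathsf{D}F|\lesssim K|F|,$$
and $L_1F$ is given by a kernel on $\mathbb{H}$ which is at least $G/2\pi$.
\end{Lemma}

Proof. We have $\varpi|\sin\phi|\le d$ and $\varpi'|\sin\phi|\le d$. So each $L_i$ has a kernel $aD^{-p}$ with $p\in\{1,2,3\}$, where $a$ and $D^2-(z-z')^2$ do not depend on $z,z'$, and $0\le a\lesssim D^{p-1}$, $D\ge d$. For $i\le4$ we have $D=d$, and the kernel of $\mathsf{D}$ is $a\nabla_xd^{-p}$. The first two bounds follow.

For odd $F$ the kernel on $\mathbb{H}$ is
$$a\big(D^{-p}-(D^2+4h_xh_y)^{-p/2}\big)\lesssim\frac{h_xh_y}{D(D^2+4h_xh_y)}\le G .$$
Similarly
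$$|\nabla_x(d^{-p}-d_*^{-p})|\lesssim d\,(d^{-p-2}-d_*^{-p-2})+h_yd_*^{-p-2}\lesssim h_yd^{-p-1}d_*^{-1}.$$
Finally $d^{-1}-d_*^{-1}=4h_xh_y/(dd_*(d+d_*))\ge2G$. $\square$

\begin{Lemma}\label{Kato}
Let $\sigma\ge0$ and $I_2\sigma\lesssim\delta$. Put $b=I_1\sigma$ and $S=\sigma+b^2/\delta$. Then
$$I_1b\lesssim\delta,\qquad I_1(b^2)\lesssim\delta b,\qquad I_1S\lesssim b,\qquad I_2S\lesssim\delta .$$
\end{Lemma}

Proof. The first bound is $I_1I_1=\pi^3I_2$. The second follows from the first and from
$$|x-w|^{-2}|w-y|^{-2}\le4|x-y|^{-2}\big(|x-w|^{-2}+|w-y|^{-2}\big),$$
which we integrate against $b(w)\sigma(y)$. It gives the third, and applying $I_1$ to the third gives the fourth. $\square$

\begin{Lemma}\label{3G}
For $S,b\ge0$ on $\mathbb{R}^3$ and $F\ge0$ on $\mathbb{H}$,
$$G(S\cdot GF+b\cdot KF)\lesssim(\sup I_2S+\sup I_1b)\,GF .$$
\end{Lemma}

Proof. Let $d_1=|x-w|$ and $d_2=|w-y|$. It suffices to show
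$$\frac{G(x,w)G(w,y)}{G(x,y)}\lesssim\frac1{d_1}+\frac1{d_2},\qquad \frac{G(x,w)K(w,y)}{G(x,y)}\lesssim\frac1{d_1^2}+\frac1{d_2^2}.$$
If $d_2\ge d/2$, then $|w-y^\lambda|\gtrsim d_*$, so that
$$G(w,y)\lesssim\frac{h_w}{h_x}G(x,y),\qquad K(w,y)\lesssim\frac1{h_x}\Big(1+\frac{h_w}{d_2}\Big)G(x,y).$$
We conclude by $h_wG(x,w)/h_x\le d_1^{-1}$ and $G(x,w)/h_x\le d_1^{-2}$. Otherwise $d_1\ge d/2$, and $G(x,w)\lesssim h_wG(x,y)/h_y$. We conclude by $h_wG(w,y)/h_y\le d_2^{-1}$ and $h_wK(w,y)/h_y\le d_2^{-2}$. $\square$

\subsection{Potentials near a circle}

Let $n=3$ or $5$, and let $d_0$ be the distance between $(\varpi,z)$ and $(\varpi',z')$. By \eqref{Kn} the kernel of $\Kp_n$ with respect to $d\varpi'dz'$ is
$$g_n=\frac1{2\pi}\Big(\frac{\varpi'}{\varpi}\Big)^{\frac{n-2}2}\int_0^\pi\frac{\sin^{n-3}\phi\,d\phi}{(s^2+4\sin^2\frac\phi2)^{\frac{n-2}2}},\qquad s=\frac{d_0}{\sqrt{\varpi\varpi'}} .$$
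As $s\to0$, the integral is $\log\frac1s+\gamma_n+O(s)$ with a constant $\gamma_n$, and its derivative is $-\frac1s+O(1)$. So, if both points are within a distance $t\le\frac1{10}$ of $(1,0)$,
\begin{equation}\label{log}
\begin{aligned}
g_n&=\frac1{2\pi}\Big(\log\frac1{d_0}+\gamma_n\Big)+O\Big(t\log\frac1{d_0}\Big),\\
\nabla g_n&=\frac1{2\pi}\nabla\log\frac1{d_0}+O\Big(\frac t{d_0}+\log\frac1{d_0}\Big).
\end{aligned}
\end{equation}

\section{Existence of the equatorial plane}

In this section $\delta$ is smaller than an absolute constant. For a given equilibrium we put
$$\sigma=e^\beta\big((1+v^2)m+2q+\tfrac12R^2|\nabla\omega|^2\big),\qquad b=I_1\sigma,\qquad S=\sigma+b^2/\delta .$$

\begin{Lemma}\label{apriori}
If $\nu\ge-\delta$, then $\nu\le0$, $I_2\sigma\lesssim\delta$, $|Z|\lesssim b$ and $|\mathbf{w}|\lesssim\delta$.
\end{Lemma}

Proof. The equations \eqref{F1}, \eqref{F2} read $\mathrm{div}(e^\beta\nabla\nu)=\sigma$ in $\mathbb{R}^3$ and $\triangle_4e^\beta=4qe^\beta$, where $0\le4qe^\beta\le2\sigma$. Hence $\nu\le0$, and by Lemma \ref{kernels}
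$$0\le1-e^\beta\lesssim I_2\sigma,\qquad|\nabla e^\beta|\lesssim b .$$
Write $\sigma=\triangle_3(e^\beta\nu)-\mathrm{div}(\nu\nabla e^\beta)$ and apply $\Kp_3$. This gives
$$I_2\sigma\lesssim\delta+\delta I_1b\lesssim\delta+\delta\sup I_2\sigma .$$
The supremum is finite, so $I_2\sigma\lesssim\delta$. Therefore $|\beta|\lesssim\delta$, $|\nabla\beta|\lesssim b$ and $m+q\lesssim\sigma$.

Now $|F_1|\lesssim\sigma+b|\nabla\nu|$. The number $N=\sup|\nabla\nu|/b$ is finite, because $b\ge c(1+r)^{-2}$ for some $c>0$. Lemmas \ref{kernels} and \ref{Kato} give $N\lesssim1+\delta N$, so $N\lesssim1$. The same argument, with $|F_3|\lesssim\sigma+b\varpi|\nabla\omega|$, gives $\varpi|\nabla\omega|\lesssim b$. Then $|F_i|\lesssim S$ for all $i$, and $|\mathbf{w}|\lesssim I_2S\lesssim\delta$. $\square$

\medskip
From now on we assume {\bf (W$_\delta$)} and {\bf (M)}. Put $E=|[\nu]|+|[\beta]|+|[A]|$.

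\begin{Lemma}\label{segment}
If the segment from $x$ to $x^\lambda$ lies in $\Fl$, then at $x$
$$|[v]|\lesssim E,\qquad |[u]+[\nu]|\lesssim\delta E .$$
\end{Lemma}

Proof. On the axis $v=j=0$ and $[u]=-[\nu]$. Let $\varpi>0$. We have
$$\varpi\Omega=A+e^{2\nu-\beta}v,\qquad \ell/\varpi=v/(e^{2\nu-\beta}+Av).$$
So $\varpi[\Omega]=k_1[v]+O(E)$ and $[\ell]/\varpi=k_2[v]+O(E)$, with $k_1,k_2\in[\frac12,2]$. By {\bf (M)} these two quantities do not have the same strict sign. Hence $|[v]|\lesssim E$ and $\varpi|[\Omega]|\lesssim E$.

By {\bf (M)} again, $\ell$ is a monotone function of $\Omega$ along the segment, apart from countably many values of $\Omega$. The derivative $\partial_z\Omega$ vanishes almost everywhere on the set where these values are taken. So $j=\ell/(1-\Omega\ell)$ may be replaced in $\int j\,d\Omega$ by a Borel function of $\Omega$, and
$$\Big|\int_x^{x^\lambda}j\,d\Omega\Big|\le\sup|j|\cdot|[\Omega]|\lesssim\delta\varpi|[\Omega]|\lesssim\delta E .$$
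By \eqref{Euler}, $[u]=-[\nu]-\frac12[\log(1-v^2)]-\int j\,d\Omega$. $\square$

\medskip
We say that $\lambda$ is \emph{admissible} if, for every $x\in\Fl\cap\mathbb{H}$, the segment from $x$ to $x^\lambda$ lies in $\Fl$ and $[P](x)\ge0$. In this case $[P]\ge0$ and $[\rho]\ge0$ on all of $\mathbb{H}$.

\begin{Lemma}\label{positive}
Let $\lambda$ be admissible and $f=[\rho+P]$. Then on $\mathbb{H}$
$$-[\nu]\ge\tfrac18Gf,\qquad E+|[\zeta]|\le C_1Gf,$$
where $C_1$ is an absolute constant.
\end{Lemma}

Proof. Put $F=\sum_i|[F_i]|$, $\bar b(x)=b(x)+b(x^\lambda)$ and $Z'=(\nabla[\nu],\nabla[\beta],\varpi\nabla[\omega])$. By \eqref{IE} and Lemma \ref{kernels},
\begin{equation}\label{diff}
|[\mathbf{w}]|\lesssim GF,\qquad|Z'|\lesssim KF .
\end{equation}
A matter term of $F_i$ has the form $a(\rho+P)$ or $aP$, where $a$ is a smooth function of $(\mathbf{w},v)$. We write
$$[a(\rho+P)]=a(x^\lambda)f+(\rho+P)(x)\,[a],$$
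and likewise for $aP$, noting that $0\le[P]\le f$. The last term occurs only for $x\in\Fl$, where Lemma \ref{segment} applies. So it is $O(\sigma|[\mathbf{w}]|)$. The other terms of $F_i$ are quadratic in $Z$ and invariant under reflection. Their differences are $O(b^2|[\mathbf{w}]|+\bar b|Z'|)$. In $F_1$ both coefficients $a$ are positive, and that of $\rho+P$ exceeds $1$. With $\mathcal{T}=S\cdot GF+\bar b\cdot KF$ we have thus shown
$$F\lesssim f+\mathcal{T},\qquad[F_1]\ge f-C\mathcal{T}.$$
Lemmas \ref{Kato} and \ref{3G} give $G\mathcal{T}\lesssim\delta\,GF$. Since $GF$ is finite at each point, the first inequality yields $GF\lesssim Gf$. With \eqref{diff} this is the upper bound. The second inequality yields $-[\nu]=L_1[F_1]\ge(\frac1{2\pi}-C\delta)Gf$. $\square$

\medskip
{\bf Proof of Theorem \ref{Th1}.} Let $\mathfrak{B}$ be a closed ball containing $\Fl$. For $g=\nu,\beta,A$ put
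$$D_\lambda g(x)=-2\int_0^1(\partial_zg)\big(\varpi,z-2t(z-\lambda)\big)\,dt .$$
This is continuous in $(x,\lambda)$, and equals $[g]/h_x$ on $\mathbb{H}$. Let $\mathcal{O}$ be the set of $\lambda$ such that
$$-D_\lambda\nu>\frac1{16C_1}\big(|D_\lambda\nu|+|D_\lambda\beta|+|D_\lambda A|\big)\quad\mbox{on }\mathfrak{B}\cap\{z\ge\lambda\}.$$
The set $\mathcal{O}$ is open and contains all large $\lambda$. Fix $\delta_0$ so small that, by Lemma \ref{segment}, $[P](x)>0$ whenever $\lambda\in\mathcal{O}$, $x\in\mathbb{H}$, and the segment from $x$ to $x^\lambda$ lies in $\Fl$.

Suppose $(\lambda,\infty)\subset\mathcal{O}$. Take $x\in\Fl$ with $z>\lambda$, and let $\lambda'$ decrease from $z$ to $\lambda$. As long as $x^{\lambda'}$ has stayed in $\Fl$, we have $P(x^{\lambda'})\ge P(x)>0$. By the continuity of $P$, the point never leaves $\Fl$. So $\lambda$ is admissible.

Since $\Fl$ is bounded and not empty, there is a least $\lambda$ with $(\lambda,\infty)\subset\mathcal{O}$. It is admissible and does not belong to $\mathcal{O}$. If $f$ were not zero almost everywhere, then $Gf/h_x$ would have a positive lower bound on each bounded subset of $\mathbb{H}$, and Lemma \ref{positive} would give $\lambda\in\mathcal{O}$. Hence $f=0$. So $P$ and $\rho$ are symmetric, $\mathbf{w}$ is symmetric by Lemma \ref{positive}, and $v$ by Lemma \ref{segment}. The assertion on lines follows from the admissibility of $\lambda$ and from $[P]>0$ for the planes above $\lambda$. $\square$

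\begin{Corollary}
There is an absolute constant $\delta_1>0$ such that every rigidly rotating equilibrium with $\nu\ge-\delta_1$, whose body is connected and meets the axis, has an equatorial plane.
\end{Corollary}

Proof. By \eqref{Euler}, $U^t$ is constant on $\partial\Fl$. At a point of $\partial\Fl$ on the axis it equals $e^{-\nu}\le e^{\delta_1}$. So $v^2\lesssim\delta_1$ on $\partial\Fl$. At the point of $\partial\Fl$ farthest from the axis, Lemma \ref{apriori} gives $\varpi|\Omega|\lesssim\sqrt{\delta_1}$. Hence $|v|\lesssim\sqrt{\delta_1}$ throughout $\Fl$, and Theorem \ref{Th1} applies. $\square$

\section{Post-Newtonian approximation}

In \S\S5--8 constants may depend on the data that have been fixed, but not on the small parameters. \emph{When a term $O(\cdot)$ or $o(\cdot)$ depends on variable unknowns, the same bound is asserted for its Lipschitz constant with respect to these unknowns in the supremum norm.} All functions on $\mathbb{R}^3$ are axisymmetric.

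\subsection{The field of a given distribution of matter}

Let $\Dm\subset\{r\le2\}$ be a compact axisymmetric set of positive volume, and let $\sigma$ be a positive multiple of its characteristic function. Put $\delta=\sup I_2\sigma$ and $b=I_1\sigma$, and let $0<v_0=O(\sqrt\delta)$. For $(\mathfrak{a},\mathfrak{p},\mathfrak{h})$ in a bounded subset of $C(\Dm)^3$ we prescribe
\begin{equation}\label{data}
4\pi(\rho+P)=\sigma\mathfrak{a},\qquad4\pi P=\delta\sigma\mathfrak{p},\qquad j=v_0\varpi^2\mathfrak{h}.
\end{equation}
The velocity is found from $j$ by \eqref{kin}, that is,
\begin{equation}\label{Sigma}
\frac vR=\Omega-\omega=\Sigma(j,R):=\frac{2j}{R^2\big(1+\sqrt{1+4j^2/R^2}\big)} .
\end{equation}

\begin{Lemma}\label{field}
For small $\delta$ the equations \eqref{IE} have a solution, with $F_i=O(r^{-4})$, $\mathbf{w}=O(\delta)$, $Z=O(b)$, $\varpi\nabla\omega=O(v_0b)$, and
\begin{align*}
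&\nu=-\Kp_3(\sigma\mathfrak{a})+O(\delta^2),\qquad\nabla\nu=-\nabla\Kp_3(\sigma\mathfrak{a})+O(\delta b),\qquad\beta,\zeta=O(\delta^2),\\
&\omega=4v_0\Kp_5(\sigma\mathfrak{a}\mathfrak{h})+O\big(v_0\delta\min\{b,\delta/\varpi\}\big).
\end{align*}
It depends continuously on $v_0$, and reflected data give the reflected solution.
\end{Lemma}

Proof. We take $F=(F_1,\dots,F_4)$ as the unknown, with the norm
$$\|F\|=\sup\frac{|F_1|+|F_2|+|F_3|/v_0+|F_4|}{\sigma+b^2/\delta},$$
and define the potentials by \eqref{IE}. On a fixed ball of this Banach space, Lemmas \ref{kernels} and \ref{Kato} give $\mathbf{w}=O(\delta)$, $Z=O(b)$ and $\varpi\nabla\omega=O(v_0b)$. Moreover $v=v_0\varpi\mathfrak{h}(1+O(\delta))$. Hence the right-hand sides of \eqref{F1}--\eqref{F4} equal
$$(\sigma\mathfrak{a},\ 0,\ -4v_0\varpi\sigma\mathfrak{a}\mathfrak{h},\ 0)+O(\delta)$$
in this norm. This is a contraction of a suitable ball. We apply the same two lemmas to the remainder. $\square$

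\subsection{Recovery of the full equations}

We shall first solve the Euler equation with an artificial constant force $k=(k_\varpi,k_z)$:
\begin{equation}\label{force}
\nabla u=\nabla\log U^t-j\nabla\Omega+k .
\end{equation}
The Bianchi identity will remove this force. It is used to recover the full equations in \cite{AKR} and \cite{Makino18} as well. Let $C^{l+}$ denote the class of functions with locally H\"older continuous derivatives of order $l$.

\begin{Lemma}\label{full}
Consider a solution given by Lemma \ref{field}. Suppose that:

a) $\rho,P$ are $C^{1+}$ functions of $u$, which vanish for $u\le0$, are smooth and positive for $u>0$, and satisfy $dP/du=\rho+P$;

b) $u$ is negative near $\partial\Dm$ and positive somewhere;

c) locally in the interior of $\Dm$, $u$ and $\Omega$ are smooth functions of $(\varpi^2,z,\nu,\beta,\omega)$, and \eqref{force} holds.

Then $k_z=0$, and $k_\varpi=0$ if and only if
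$$\mathcal{I}:=\int_{-\infty}^\infty(e^\beta\partial_\varpi\zeta)(0,z)\,dz=0 .$$
If $k=0$, then \eqref{EE} holds, and the metric is $C^2$ on $\mathbb{R}^4$ and smooth away from $\partial\Fl$.
\end{Lemma}

Proof. Since the $F_i$ are bounded, $\nu,\beta\in C^{1+}$, and $\zeta$ is $C^{1+}$ on the closed half-plane. The equation $\triangle_5\omega-\nabla(4\nu-3\beta)\cdot\nabla\omega=-4m(\Omega-\omega)$ has bounded coefficients and a bounded right-hand side, so $\omega\in C^{1+}$. By Schauder's estimates all four potentials are then $C^{2+}$ on the closed half-plane and $C^{3+}$ for $\varpi>0$.

Far out $e^\beta$ is $\triangle_4$-harmonic, so $\nabla^2\Pi=O(r^{-3})$. The function $L_4F_4$ is the logarithmic potential of the odd extension of $F_4=O(r^{-4})$, so its gradient is $O(r^{-2})$. The same bound for $\nabla L_5F_2$ follows from its kernel. Hence $\mathcal{E}=O(r^{-2})$.

We integrate \eqref{Bianchi} over the half-plane and use \eqref{axis} and \eqref{force}. The result is
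$$(\mathcal{I},0)=8\pi k\iint\Pi e^{2\zeta-2\nu}(\rho+P)\,d\varpi dz,$$
which proves the first assertions. If $k=0$, then \eqref{Bianchi} says that $\mathcal{E}_{\varpi\varpi}-i\mathcal{E}_{\varpi z}$ is a holomorphic function of $\varpi+iz$. It is real on the axis and tends to $0$ at infinity, so it vanishes.

By \eqref{axis} we now have $\partial_\varpi\zeta=0$ on the axis. So the even extension of $\zeta$ is $C^{2+}$ and solves \eqref{F4} across the axis, and $\zeta-\beta$ vanishes there to second order. This makes the metric $C^2$ in Cartesian co-ordinates. Elliptic regularity gives the smoothness away from $\partial\Fl$. $\square$

\subsection{The linearized Lane-Emden equation}

The next fact is classical; compare \cite{JM}. Let $\Gamma$ be the logarithmic potential in $\mathbb{R}^2$ or the Newtonian potential in $\mathbb{R}^3$, normalized by $-\triangle\Gamma=1$. Let $f\in C^{1+}$ vanish on $(-\infty,0]$ and be positive on $(0,\infty)$. Let $\theta(s)$, $s=|X|$, be a radial solution of $-\triangle\theta=f(\theta)$ in $\mathbb{R}^N$, $N=2,3$, which is positive at $0$ and has a zero.

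\begin{Lemma}\label{Emden}
If a continuous function satisfies $\varphi=\Gamma[f'(\theta)\varphi]+c+\kappa\cdot X$ with constant $c$ and $\kappa$, then $\kappa=0$, and $\varphi$ is the sum of a radial function and a linear combination of the $\partial_i\theta$.
\end{Lemma}

Proof. We have $\partial_i\theta=\Gamma[f'(\theta)\partial_i\theta]$. Multiplying the equation by $f'(\theta)\partial_i\theta=\partial_if(\theta)$ and integrating, we get $\kappa_i\int f(\theta)=0$.

Let $\varphi_k(s)$ be a component of $\varphi$ of angular degree $k\ge1$. It is regular at $0$ and decays at infinity. For $k=1$ it is a multiple of $\theta'$. If $k\ge2$ and $\varphi_k\not\equiv0$, we may suppose $\varphi_k>0$ on $(0,s_1)$, where $s_1\le\infty$ is its first zero. With $g=-\theta'>0$, the function $s^{N-1}(g\varphi_k'-g'\varphi_k)$ vanishes at $0$ and has the positive derivative $(k(k+N-2)-N+1)s^{N-3}g\varphi_k$. But its limit at $s_1$ is not positive, a contradiction. $\square$

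\section{Rings without an equatorial plane}

\subsection{The limit problem}

Let $X=(s\cos\psi,s\sin\psi)\in\mathbb{R}^2$, and put
$$\Gp g(X)=-\frac1{2\pi}\int\log|X-X'|\,g(X')\,dX',\qquad\Gp_0g=\Gp g-(\Gp g)(0).$$
For $h>0$ let
$$f(H)=\Big(\frac{H_+}{H_++h}\Big)^{3/2},\qquad H_+=\max\{H,0\}.$$
Let $\theta$ be the radial solution of $-\triangle\theta=f(\theta)$ with $\theta(0)=1$, so that $\theta=1+\Gp_0f(\theta)$. Since $s\theta'$ is negative and non-increasing, $\theta$ has one zero $s_1$. Put $M=\int f(\theta)\,dX$. Given $a>0$, take a closed disk $\mathbb{D}$ with centre $0$ and radius larger than $s_1$, on which $a+\theta>0$. The operator
$$\mathcal{A}J=(a+\theta)J-\Gp_0[f(\theta)J]$$
on $C(\mathbb{D})$ is Fredholm of index $0$.

\begin{Proposition}\label{resonance}
We can choose $h$ and $a$ so that $\mathrm{Ker}\,\mathcal{A}$ is spanned by $J_2(s)\cos2\psi$ and $J_2(s)\sin2\psi$, with $J_2>0$ for $s>0$. The range of $\mathcal{A}$ then consists of the $g$ such that $\int f(\theta)J'g\,dX=0$ for all $J'\in\mathrm{Ker}\,\mathcal{A}$.
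\end{Proposition}

Proof. Put $V_a=f(\theta)/(a+\theta)$ for $s\le s_1$, and $V_a=0$ for $s>s_1$. Let $\mu(a)$ be the maximum of $\int V_a\varphi^2/\int|\nabla\varphi|^2$ over the functions $\varphi=\varphi_2(s)\sin2\psi$ on $\mathbb{R}^2$. It is continuous in $a$, and tends to $0$ as $a\to\infty$.

Since $f\le1$, we have $\theta\ge1-s^2/4$. So, as $h\to0$, $f(\theta)\to1$ and $\theta\to1-s^2/4$ for $s<2$. Fix a test function $\varphi$ equal to $\sin2\psi$ near $s=2$. Then $\int_{s<2}\varphi^2/(a+1-s^2/4)\to\infty$ as $a\to0$. Taking first $a$ and then $h$ small, we get $\mu(a)>1$. We keep this $h$ and increase $a$ until $\mu(a)=1$. The maximizer satisfies $\varphi=\Gp_0[V_a\varphi]$, so $\varphi/(a+\theta)\in\mathrm{Ker}\,\mathcal{A}$.

Conversely let $\mathcal{A}J=0$. Then $\varphi=\Gp_0[f(\theta)J]$ solves $-\triangle\varphi=V_a\varphi$ in $\mathbb{R}^2$ and vanishes at $0$. So its radial part is zero. A Fourier component $\varphi_k$, $k\ge1$, is a multiple of $s^{-k}$ for $s\ge s_1$. On $\mathbb{D}$ it is $(a+\theta)J_k$, where
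$$\big(s(a+\theta)^2J_k'\big)'=k^2(a+\theta)^2J_k/s .$$
Hence $J_k$, if it is not zero, has a fixed strict sign for $s>0$, and so has $\varphi_k$. The identity
$$\big(s(\varphi_k\varphi_2'-\varphi_2\varphi_k')\big)'=(4-k^2)\varphi_k\varphi_2/s,$$
with $\varphi_2$ the maximizer, integrated over $(0,\infty)$, now gives $k=2$.

Finally $\int f(\theta)J'\mathcal{A}J=0$ for $J'\in\mathrm{Ker}\,\mathcal{A}$, by the symmetry of $\Gp$ and because $\int f(\theta)J'=0$. The range has codimension $2$, so this characterizes it. $\square$

\medskip
We fix such $h,a,\mathbb{D}$. The equation $\mathcal{A}J=-X_1/2$ has a solution $J_1(s)\cos\psi$, and clearly $J_1\not\equiv0$ on $(0,s_1)$. Put
\begin{equation}\label{Jstar}
J_*=J_1(s)\cos\psi+J_2(s)\sin2\psi .
\end{equation}
This also solves $\mathcal{A}J_*=-X_1/2$, and it is not even in $X_2$.

Consider the following system for $(H,\kappa,J,t)\in C(\mathbb{D})\times\mathbb{R}^2\times C(\mathbb{D})\times\mathbb{R}^2$:
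\begin{subequations}
\begin{align}
&H-1-\Gp_0f(H)-\kappa\cdot X=0,\label{lim1}\\
&\big(a+1+\Gp_0f(H)\big)J-\Gp_0[f(H)J]+\tfrac12X_1+t_1J+t_2J^2=0.\label{lim2}
\end{align}
\end{subequations}
We impose the side conditions that $H-\theta$ is orthogonal in $L^2(\mathbb{D})$ to $X_1,X_2$, and $J-J_*$ to $\mathrm{Ker}\,\mathcal{A}$.

\begin{Proposition}\label{nondeg}
The point $(\theta,0,J_*,0)$ solves this system, and the linearized operator there is invertible.
\end{Proposition}

Proof. The linearized operator is block triangular, and both diagonal blocks are Fredholm of index $0$. Let $(\dot H,\dot\kappa)$ lie in the kernel of the first. By Lemma \ref{Emden}, $\dot\kappa=0$. The radial part of $\dot H$ solves a homogeneous ordinary differential equation and vanishes at $0$, so it is zero. The side condition excludes $\partial_i\theta$.

The second block is $(\dot J,\dot t)\mapsto\mathcal{A}\dot J+\dot t_1J_*+\dot t_2J_*^2$. We have
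\begin{align*}
&\int f(\theta)J_2\cos2\psi\,J_*\,dX=0,\qquad\int f(\theta)J_2\sin2\psi\,J_*\,dX=\pi\int f(\theta)J_2^2\,s\,ds>0,\\
&\int f(\theta)J_2\cos2\psi\,J_*^2\,dX=\frac\pi2\int f(\theta)J_2J_1^2\,s\,ds>0 .
\end{align*}
By Proposition \ref{resonance}, $J_*$ and $J_*^2$ span a complement of the range of $\mathcal{A}$. $\square$

\subsection{Solutions with an artificial force}

Let $\eps>0$ be small, and put
$$\eta=\eps^{1/2},\qquad\alpha=\eps\eta,\qquad\Lambda=\log\frac1\alpha,\qquad v_0=\mu\sqrt{\eps\Lambda}.$$
Here $\mu\in[\mu_*/2,2\mu_*]$ is a parameter, and $\mu_*=\sqrt{M/4\pi}$. Let $\Dm$ be the solid torus
$$\varpi=1+\alpha X_1,\qquad z=\alpha X_2,\qquad X\in\mathbb{D}.$$
The subscript $c$ denotes values at $X=0$. We take $u=\eps H$ and
\begin{equation}\label{EOS}
4\pi(\rho+P)=\frac{\eps}{\alpha^2}f(H),\qquad4\pi P=\frac{\eps^2}{\alpha^2}\int_0^Hf,\qquad j=v_0(1+\eta J).
\end{equation}
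Then $dP/du=\rho+P$ and $d\rho/dP=f'/(\eps f)-1$. For small $\eps$ the latter exceeds $1$ on $0<H\le2$. So \eqref{EOS} defines an equation of state as in Theorem \ref{Th2}, ii).

We apply Lemma \ref{field} with $\sigma=\eps\alpha^{-2}$ on $\Dm$. Then $\delta$ is comparable to $\eps\Lambda$, and
\begin{equation}\label{bring}
b\lesssim\frac{\eps}{(\alpha+D)(1+D)},\qquad D=\sqrt{(\varpi-1)^2+z^2}.
\end{equation}
By \eqref{log} we have on $\Dm$
\begin{align*}
\nu-\nu_c&=-\eps\,\Gp_0f(H)+O(\delta^2),\\
\omega-\omega_c&=4\eps v_0\,\Gp_0[f(H)(1+\eta J)]+O(v_0\delta^2),\\
\log(R/R_c)&=\alpha X_1+2\eps\,\Gp_0f(H)+O(\delta^2).
\end{align*}
Since $\partial\Sigma/\partial\log R=-2j(1+O(\delta))$, it follows that
$$\Sigma(j,R)-\Sigma(j,R_c)=-v_0(1+\eta J)\big(2\alpha X_1+4\eps\,\Gp_0f(H)\big)+O(v_0\delta^2).$$
When we add this to $\omega-\omega_c$, the terms of order $\eps v_0$ cancel. As $\eps\eta=\alpha$, we get
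\begin{equation}\label{cancel}
\frac{\Omega-\omega_c-\Sigma(j,R_c)}{4\alpha v_0}=\Gp_0[f(H)J]-J\,\Gp_0f(H)-\frac{X_1}2+O(\eta+\delta^2/\alpha).
\end{equation}
Note that $\delta^2/\alpha=O(\eps^{1/2}\Lambda^2)$ tends to $0$.

Let $\Sigma_2(j)$ be the Taylor polynomial of degree $2$ of $\Sigma(\cdot,R_c)$ at $v_0$. We have $\Sigma(j,R_c)-\Sigma_2(j)=O(v_0^3\eta^3)=o(\alpha v_0)$. We take the rotation law
$$\Phi(j)=\omega_c+\Sigma_2(j)+4\alpha v_0\big((a+1+t_1)J+t_2J^2\big),\qquad J=\frac{j/v_0-1}{\eta}.$$
This is a polynomial of degree at most $2$ in $j$, and $\Phi'=1+O(\delta)$ on the range of $j$. The equations to be solved are
\begin{subequations}
\begin{align}
&u=\eps+\log\frac{U^t}{U^t_c}-\int_{j_c}^jj'\Phi'(j')\,dj'+\eps\kappa\cdot X,\label{ring1}\\
&\Omega=\Phi(j).\label{ring2}
\end{align}
\end{subequations}
In \eqref{ring1} the integral and the variation of $\log(1-v^2)$ are both $O(v_0^2\eta)=O(\eps\Lambda\eta)$. So \eqref{ring1}, divided by $\eps$, is \eqref{lim1} with a right-hand side $o(1)$. By \eqref{cancel}, the equation \eqref{ring2} is \eqref{lim2} with a right-hand side $o(1)$.

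The left-hand sides of \eqref{lim1}, \eqref{lim2} are of class $C^1$. By Proposition \ref{nondeg} and the contraction principle, there is for small $\eps$ a solution $(H,\kappa,J,t)$. It is continuous in $\mu$, and it tends to $(\theta,0,J_*,0)$ as $\eps\to0$, uniformly in $\mu$.

The function $j$ is continuous and solves $\Phi(j)-\Sigma(j,R)=\omega$. The derivative of the left-hand side with respect to $j$ is
$$2\log(R/R_c)+4\eps(a+1)+o(\eps)=4\eps\big(a+\theta+o(1)\big)>0 .$$
So locally $j$, $\Omega$ and $u$ are analytic functions of $(\varpi,z,\nu,\beta,\omega)$. The hypotheses of Lemma \ref{full} hold, with $k=\eps\kappa/\alpha$.

\subsection{Removal of the force}

We use the virial identity of \cite{Bonazzola} to select $\mu$. Double integrals are over the half-plane, with respect to $d\varpi dz$. By the divergence theorem and the kernels of $L_4,L_5$,
$$\int\partial_\varpi\zeta(0,z)\,dz=-\iint F_4,\qquad\int|\partial_\varpi\zeta(0,z)|\,dz\lesssim\iint(|F_2|+|F_4|).$$
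By \eqref{bring}, $\iint b^2=O(\eps^2\Lambda)$. Moreover
$$\iint q=O(\eps^2),\qquad\iint|\varpi\nabla\omega|^2=O(v_0^2\eps^2\Lambda),\qquad\iint v^2m=\mu^2M\eps^2\Lambda(1+o(1)).$$
For $\alpha\Lambda\le D\le1/\Lambda$, Lemma \ref{field} and \eqref{log} give $|\nabla\nu|=(1+o(1))\eps M/(2\pi D)$. The rest of the half-plane contributes $O(\eps^2\log\Lambda)$ to $\iint|\nabla\nu|^2$, by \eqref{bring}. So $\iint|\nabla\nu|^2=(1+o(1))\eps^2M^2\Lambda/2\pi$. Since $\beta=O(\delta^2)$, we conclude that
$$\mathcal{I}=2M\eps^2\Lambda\big(\mu_*^2-\mu^2+o(1)\big).$$
The quantity $\mathcal{I}$ is continuous in $\mu$, so it vanishes for some $\mu$. For this value, Lemma \ref{full} shows that $\kappa=0$ and that \eqref{EE} holds. This $\mu$ tends to $\mu_*$, which corresponds to the Newtonian speed of a thin ring \cite{Dyson}.

\medskip
{\bf Proof of Theorem \ref{Th2}.} We have constructed an equilibrium satisfying ii) and iii), for which $\sup|\nu|$ and $\sup|v|$ tend to $0$ with $\eps$. In $\Fl$ the potentials solve an analytic elliptic system, so the solution is analytic there. The shape of $\Fl$ is verified in \S8.

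Suppose there were an equatorial reflection for a sequence $\eps\to0$. By \S2 it acts as $z\mapsto2\lambda-z$ and preserves $\Fl$ and $j$. Since $H\to\theta$, we have $\lambda=o(\alpha)$. Since $J\to J_*$ uniformly, $J_*$ would be even in $X_2$ for $s<s_1$. This contradicts \eqref{Jstar}. $\square$

\section{Stars without an equatorial plane}

We assume {\bf (A)} and put $n=1/(\gamma-1)$, so that $1<n<5$. Let $\theta$ be the Lane-Emden function of index $n$, scaled so that $-\triangle_3\theta=\theta_+^n$ and its zero is $r=1$. Then $\theta=\theta_\infty+\Kp_3\theta_+^n$ with a constant $\theta_\infty<0$.

\subsection{Two families of level surfaces}

Fix a function $\chi\in C_0^\infty((1,2))$ with $\chi\ge0$ and $\chi\not\equiv0$. For small $\eta>0$ put
$$w_0(T)=\chi\Big(\frac{1-T}\eta\Big),\qquad Y_0=4\Kp_5[\theta_+^nw_0(\varpi^2)] .$$
So $Y_0$ is the dragging potential of a rotating cylindrical shell near the rim of the star. We use the co-ordinates $s=(1-\varpi^2)/\eta$ and $\xi=z/\sqrt\eta$. The part of the unit ball with $s\le1$ is the lens $\mathfrak{L}=\{\xi^2\le s\le1\}$.

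On the support of the source we have $\theta=\frac12|\theta'(1)|\eta(s-\xi^2)(1+O(\eta))$. Hence \eqref{log} gives, uniformly on $\mathfrak{L}$ as $\eta\to0$,
$$Y_0=C_\eta+c_\eta\big(Q(\xi^2)+o(1)\big),$$
with constants $C_\eta$ and $c_\eta>0$, where
$$Q(\xi^2)=-\int\log|\xi-\xi'|\,\bar\chi(\xi'^2)\,d\xi',\qquad\bar\chi(t)=\int\chi(s)(s-t)_+^n\,ds .$$
Since $\mathrm{p.v.}\int(\xi'^2-t)^{-1}d\xi'=0$ for $t>0$, we have
$$Q'(t)=\frac12\int_{-\infty}^\infty\frac{\bar\chi(\xi'^2)-\bar\chi(t)}{\xi'^2-t}\,d\xi' .$$
The function $\bar\chi$ is convex and non-increasing, and strictly so on $[0,1]$. Therefore $Q$ is strictly decreasing and strictly convex on $[0,1]$. Put $\hat Q=(Q-Q(1))/(Q(0)-Q(1))$, and define $a>0$ by $\hat Q(\frac12)=\frac12-5a$. We now fix $\eta$ small, and constants $Y_*$ and $k_*>0$, so that $y=(Y_0-Y_*)/k_*$ satisfies
\begin{equation}\label{lens}
\hat Q(\xi^2)<\varpi^2y<\hat Q(\xi^2)+a\quad\mbox{on }\mathfrak{L}.
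\end{equation}
In particular $y>0$ near $\mathfrak{L}$.

Take smooth non-increasing functions $\lambda^\pm(\tau)\ge0$, constant for $\tau\le0$, such that
\begin{align*}
&\lambda^-=1\ \mbox{ for }\tau\le1-2a,&&\lambda^-=0\ \mbox{ for }\tau\ge1-a,\\
&\lambda^+>1\ \mbox{ for }\tau<1-3a,&&\lambda^+=\lambda^-\ \mbox{ for }\tau\ge1-3a .
\end{align*}
Near $\mathfrak{L}$ the equation
\begin{equation}\label{tau}
\tau-\lambda^\pm(\tau)\varpi^2y=s
\end{equation}
has a unique root $\tau^\pm$, because the $\tau$-derivative of its left-hand side is at least $1$. For $s>1-a$ we put $\tau^\pm=s$, which is consistent with this. Thus $\tau^\pm$ is a continuous root of \eqref{tau}, with the same bound on the derivative, on a ball $\Dm=\{r\le r_0\}$, $1<r_0<2$. It is even in $z$.

On $\mathfrak{L}\cap\{z=0\}$ we have $\varpi^2y>1$ by \eqref{lens}, and hence $\tau^\pm>1-2a$. Decreasing $r_0$ we get
\begin{equation}\label{equator}
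\tau^+=\tau^->1-\tfrac52a\quad\mbox{on }\Dm\cap\{z=0\}.
\end{equation}
On the other hand, at the surface points $s=\xi^2=\frac12$ we have $s+\varpi^2y<1-4a$, and hence $\tau^-<1-4a$. So the set $\{\tau^-<1-3a\}$ meets the open unit ball, but not the equatorial plane. These are the two caps. In the caps $\tau^-<\tau^+<1-3a$, and so $\lambda^+(\tau^+)>\lambda^-(\tau^-)$ by \eqref{tau}. Outside them $\tau^+=\tau^-$.

Put
$$T_0^\pm=1-\eta\tau^\pm,\qquad l^\pm(T)=\frac{\eta}{k_*}\lambda^\pm\Big(\frac{1-T}\eta\Big).$$
Then \eqref{tau} reads
\begin{equation}\label{T0}
T_0^\pm=\varpi^2\big(1-l^\pm(T_0^\pm)(Y_0-Y_*)\big).
\end{equation}
The supports of $w_0$ and $l^\pm$ are disjoint, and $w_0(T_0^\pm)=w_0(\varpi^2)$. For $\eps>0$ define
$$w_\eps^\pm=w_0+\frac{\eps}{l^\pm+\sqrt\eps},\qquad l_\eps^\pm=l^\pm+\frac{\eps}{w_0+\sqrt\eps}.$$
Then $w_\eps^\pm l_\eps^\pm=\eps$. A function $g\ge0$ with bounded $g''$ satisfies $g'^2\le2g\sup|g''|$. It follows that $w_\eps^\pm\to w_0$ and $l_\eps^\pm\to l^\pm$ in $C^1$ as $\eps\to0$. In particular
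\begin{equation}\label{small}
\sup|l_\eps^\pm\,(w_\eps^\pm)'|\to0 .
\end{equation}

\subsection{Existence of solutions}

Put $u=\eps H$. By {\bf (A)} we can choose the unit of length, depending on $\eps$, so that
$$4\pi(\rho+P)=\eps H_+^n(1+O(\eps)),\qquad4\pi P=\frac{\eps^2}{n+1}H_+^{n+1}(1+O(\eps)).$$
The unknowns are $H\in C(\Dm)$ with $\int_\Dm z(H-\theta)=0$, a number $\kappa$, and $\mathfrak{h}\in C(\Dm)$. They vary in a small fixed neighbourhood of $(\theta,0,w_0(\varpi^2))$. We apply Lemma \ref{field} with $\sigma=\eps$ on $\Dm$, $v_0=\eps$ and $j=\eps\varpi^2\mathfrak{h}$. Then $v=O(\eps)$, $\beta=O(\eps^2)$ and
\begin{equation}\label{PN}
\nu=-\eps\Kp_3H_+^n+O(\eps^2),\qquad Y:=\omega/\eps^2=4\Kp_5[H_+^n\mathfrak{h}]+O(\eps).
\end{equation}
Compare the equation
\begin{equation}\label{T}
T(1-v^2)=R^2\big(1-l_\eps^\pm(T)(Y-Y_*)\big)
\end{equation}
with \eqref{T0}. For a small fixed $\varrho\le\eta a/2$, it has at each point of $\Dm$ exactly one root $T^\pm$ with $|T^\pm-T_0^\pm|\le\varrho$, and this root is non-degenerate. Where $\tau^-\ge1-\frac52a$, the two signs give the same equation on this interval. By \eqref{equator} this includes a neighbourhood of the equatorial plane.

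We therefore use the sign $+$ for $z\ge0$ and the sign $-$ for $z\le0$, and omit it from the notation. With $\Psi(T)=\int_0^Ttw_\eps w_\eps'\,dt$, the equations to be solved are
\begin{subequations}
\begin{align}
&H=\theta_\infty+\frac1\eps\log U^t-\eps\Psi(T)+\kappa z,\label{star1}\\
&\mathfrak{h}=\frac{e^{2\beta-4\nu}}{1-v^2}\big(w_\eps(T)-\eps(Y-Y_*)\big).\label{star2}
\end{align}
\end{subequations}
By \eqref{PN}, the first equation reads
$$\mathcal{L}(H-\theta,\kappa)=\Kp_3\big[H_+^n-\theta_+^n-n\theta_+^{n-1}(H-\theta)\big]+O(\eps),$$
where $\mathcal{L}(\varphi,\kappa)=\varphi-\Kp_3[n\theta_+^{n-1}\varphi]-\kappa z$, and $\theta_+^{n-1}$ vanishes for $r\geq1$.

The operator $\mathcal{L}$ is Fredholm of index $0$, and it is injective by Lemma \ref{Emden}. Indeed the side condition excludes $\partial_z\theta$. The radial part of an element of the kernel is a multiple of $\frac2{n-1}\theta+r\theta'$; this function tends to $\frac{2}{n-1}\theta_\infty\ne0$, while the element tends to $0$.

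Inverting $\mathcal{L}$, we write \eqref{star1}, \eqref{star2} as the fixed point problem of a map $\mathcal{M}$. In a small neighbourhood, the $(H,\kappa)$-component of $\mathcal{M}$ has Lipschitz constant at most $\frac14$ in $(H,\kappa)$, and $O(\eps)$ in $\mathfrak{h}$. By \eqref{T}, $|\partial T/\partial Y|\lesssim l_\eps(T)$, while $v$ and $R$ vary only by $O(\eps)$. So, by \eqref{small}, the $\mathfrak{h}$-component has Lipschitz constant $o(1)$. The centre of the neighbourhood is moved by $o(1)$. Hence $\mathcal{M}$ has a unique fixed point there, which tends to the centre as $\eps\to0$.

At the fixed point, \eqref{T}, \eqref{star2}, \eqref{kin} and $w_\eps l_\eps=\eps$ give
$$j=\eps\,Tw_\eps(T),\qquad\Omega=\eps\,w_\eps(T)+\eps^2Y_* .$$
Insert $v=R(\Omega-\omega)$, with this $\Omega$, in \eqref{T}. The $T$-derivative changes by $O(\eps^2)$ only, so $T$ is locally a smooth function of $(R^2,\omega)$. Moreover $j\nabla\Omega=\eps^2\nabla\Psi(T)$. Thus Lemma \ref{full} applies with $k=(0,\eps\kappa)$. It gives $\kappa=0$, and we have an equilibrium which solves \eqref{EE}.

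\subsection{The exterior field}

Let a tilde denote the reflection $z\mapsto-z$. The reflected solution is the fixed point of the map $\tilde{\mathcal{M}}$ obtained by interchanging the signs $\pm$. The two maps use different equations only where $\tau^-<1-\frac52a$. There $(1-T^\pm)/\eta<1-2a$, so that $l^\pm\ge\eta/k_*$ and $w_\eps^\pm=\eps/(l^\pm+\sqrt\eps)$.

Evaluate $\mathcal{M}-\tilde{\mathcal{M}}$ at our solution. Its $(H,\kappa)$-component is $O(\eps^2)$. Its $\mathfrak{h}$-component is $\eps g+o(\eps)$, where
$$g=\mathrm{sgn}(z)\Big(\frac1{l^+(T_0^+)}-\frac1{l^-(T_0^-)}\Big)\ \mbox{ in the caps},\qquad g=0\ \mbox{ elsewhere}.$$
Since $\tilde{\mathcal{M}}$ is a contraction, the two fixed points differ by $O(\eps)$. The Lipschitz bounds for the separate components then give
$$H-\tilde H=O(\eps^2),\qquad\mathfrak{h}-\tilde{\mathfrak{h}}=\eps g+o(\eps).$$
By \eqref{PN}, whose error terms are Lipschitz,
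$$\nu-\tilde\nu=O(\eps^3),\qquad\omega-\tilde\omega=4\eps^3\Kp_5[\theta_+^ng]+o(\eps^3).$$
The function $\theta_+^ng$ is odd in $z$, non-positive for $z>0$, and not identically zero. So $\Kp_5[\theta_+^ng]<0$ for $z>0$. At the points $z=\pm2$ of the axis we obtain, with some $c>0$,
\begin{equation}\label{asym}
\nu(0,2)-\nu(0,-2)=O(\eps^3),\qquad\omega(0,2)-\omega(0,-2)\le-c\eps^3 .
\end{equation}

{\bf Proof of Theorem \ref{Th3}.} Suppose that the exterior region had an equatorial reflection. It preserves $\nu$ and $\omega$, which are determined by the scalar products of $\partial_t$ and $\partial_\phi$. It maps $(0,2)$ to a point $(0,z')$ of the southern half of the axis.

By Lemma \ref{field}, $\nu/\eps$ converges in $C^1$ to $\theta_\infty-\theta$, which equals $\theta_\infty/r$ for $r\ge1$. So $\nu(0,z')=\nu(0,2)$ and \eqref{asym} give $z'=-2+O(\eps^2)$. Near $(0,-2)$, interior estimates for \eqref{F3} give $\nabla\omega=O(\eps^2)$. Hence $\omega(0,2)=\omega(0,z')=\omega(0,-2)+O(\eps^4)$. For small $\eps$ this contradicts \eqref{asym}. The remaining assertions are verified in the next section. $\square$

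\section{Physical vacuum boundary}

In both constructions $\nabla u$ is given by \eqref{Euler2} throughout $\Dm$. By Lemma \ref{field},
$$\nabla u=\nabla\Kp_3(\sigma\mathfrak{a})+O\big(\delta b+v_0^2(1+b)\big).$$
For the star, $\delta$, $b$ and $v_0$ are $O(\eps)$, so $H\to\theta$ in $C^1(\Dm)$. For the ring, we multiply by $\alpha/\eps$ and use \eqref{log} and \eqref{bring}. This gives $H\to\theta$ in $C^1(\mathbb{D})$.

In both cases the limit $\theta$ is radial and decreasing, with $\theta'<0$ at its zero. By the implicit function theorem, $\partial\Fl=\{u=0\}$ is a graph over the sphere, or over the torus $s=s_1$, and the outer normal derivative of $u$ is finite and negative on it. Near the vacuum $dP/d\rho$ is a smooth function of $u$ with a simple zero at $u=0$. So the outer normal derivative of $dP/d\rho$ is finite and negative as well, which is the physical vacuum condition. This completes the proofs of Theorems \ref{Th2} and \ref{Th3}.

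\section{Discussion}

In weak fields the symmetry is decided by the rotation law. If $\Omega$ is a non-increasing function of $j$, there is an equatorial plane by Theorem \ref{Th1}. If $\Omega$ is an increasing polynomial in $j$, there need not be one by Theorem \ref{Th2}. By Theorem \ref{Th3}, a vacuum field without equatorial symmetry can be generated by a nearly spherical polytrope.

Let us state the limits of these results. The equation of state of the rings depends on $\eps$, and it was chosen nearly incompressible in order to produce the resonance. In the stars of Theorem \ref{Th3} the equation of state is prescribed, but the curve traced by $(j,\Omega)$ has two branches, one for each cap. We make no claim about the stability of either family. The constant $\delta_0$ could be computed from the proof, but we have not done so, and we do not claim that it covers neutron stars.

The main question which remains open is whether every rigidly rotating equilibrium has an equatorial plane, with no bound on the redshift. Theorem \ref{Th1} shows that a counterexample must be strongly relativistic. Theorems \ref{Th2} and \ref{Th3} show that a proof must make use of the rotation law.

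\begin{thebibliography}{99}

\bibitem{Abramowicz} M. A. Abramowicz, Rayleigh and Solberg criteria reversal near black holes: the optical geometry explanation, arXiv:astro-ph/0411718.

\bibitem{AKR} H. Andr\'easson, M. Kunze and G. Rein, Existence of axially symmetric static solutions of the Einstein-Vlasov system, Comm. Math. Phys., 308 (2011), 23--47.

\bibitem{Bonazzola} S. Bonazzola, The virial theorem in general relativity, Astrophys. J., 182 (1973), 335.

\bibitem{BGSM} S. Bonazzola, E. Gourgoulhon, M. Salgado and J.-A. Marck, Axisymmetric rotating relativistic bodies: a new numerical approach for `exact' solutions, Astron. Astrophys., 278 (1993), 421.

\bibitem{BI} E. M. Butterworth and J. R. Ipser, On the structure and stability of rapidly rotating fluid bodies in general relativity I, Astrophys. J., 204 (1976), 200--223.

\bibitem{CLO} W. Chen, C. Li and B. Ou, Classification of solutions for an integral equation, Comm. Pure Appl. Math., 59 (2006), 330--343.

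\bibitem{CZ} M. Cranston and Z. Zhao, Conditional transformation of drift formula and potential theory for $\frac12\Delta+b(\cdot)\cdot\nabla$, Comm. Math. Phys., 112 (1987), 613--625.

\bibitem{Dyson} F. W. Dyson, The potential of an anchor ring II, Philos. Trans. Roy. Soc. London A, 184 (1893), 1041.

\bibitem{GNN} B. Gidas, W.-M. Ni and L. Nirenberg, Symmetry and related properties via the maximum principle, Comm. Math. Phys., 68 (1979), 209--243.

\bibitem{Gourgoulhon} E. Gourgoulhon, An introduction to the theory of rotating relativistic stars, arXiv:1003.5015.

\bibitem{Heilig} U. Heilig, On the existence of rotating stars in general relativity, Comm. Math. Phys., 166 (1995), 457--493.

\bibitem{JM} J. Jang and T. Makino, On slowly rotating axisymmetric solutions of the Euler-Poisson equations, Arch. Ration. Mech. Anal., 225 (2017), 873--900.

\bibitem{KEH} H. Komatsu, Y. Eriguchi and I. Hachisu, Rapidly rotating general relativistic stars I, Mon. Not. Roy. Astron. Soc., 237 (1989), 355.

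\bibitem{Lichtenstein} L. Lichtenstein, Gleichgewichtsfiguren rotierender Fl\"ussigkeiten, Springer, Berlin, 1933.

\bibitem{Lindblom77} L. Lindblom, Mirror planes in Newtonian stars with stratified flows, J. Math. Phys., 18 (1977), 2352.

\bibitem{Lindblom92} L. Lindblom, On the symmetries of equilibrium stellar models, Philos. Trans. Roy. Soc. London A, 340 (1992), 353.

\bibitem{Makino18} T. Makino, On slowly rotating axisymmetric solutions of the Einstein-Euler equations, arXiv:1705.07392.

\bibitem{Makino20} T. Makino, On the axisymmetric metric generated by a rotating perfect fluid with the vacuum boundary, arXiv:2008.13179.

\bibitem{MRV} M. Mars, B. Reina and R. Vera, Existence and uniqueness of compact rotating configurations in GR in second order perturbation theory, arXiv:2007.12552.

\bibitem{Masood} A. K. M. Masood-ul-Alam, Proof that static stellar models are spherical, Gen. Relativ. Gravit., 39 (2007), 55--85.

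\bibitem{Serrin} J. Serrin, A symmetry problem in potential theory, Arch. Ration. Mech. Anal., 43 (1971), 304--318.

\bibitem{Sweers} G. Sweers, Positivity for a strongly coupled elliptic system by Green function estimates, J. Geom. Anal., 4 (1994), 121--142.

\bibitem{Wavre} R. Wavre, Figures plan\'etaires et g\'eod\'esie, Gauthier-Villars, Paris, 1932.

\end{thebibliography}

\end{document}
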